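\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\P{\mathbb{P}}\def\E{\mathbb{E}}
\def\ue{\underline{e}}\def\oe{\overline{e}}
\def\A{\mathcal{A}}\def\I{\mathcal{I}}\def\bQ{\overline{Q}}
\def\osc{\operatorname{osc}}\def\Var{\operatorname{Var}}\def\Cov{\operatorname{Cov}}
\def\eps{\varepsilon}

\title{The random walk in Dirichlet environment is diffusive in dimension $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the random walk on $\Z^2$ whose exit probabilities are i.i.d.\ Dirichlet vectors with four equal weights $\alpha$. Its annealed version is the directed edge reinforced random walk. We prove the quenched invariance principle, with the usual scaling $\sqrt n$, whenever finite traps have integrable exit times, that is, for $\alpha>1/6$. The disorder is not assumed to be small. For every $\alpha>0$ we also show that the annealed probability of crossing a strip of width $L$ is asymptotic to $\log L/(2\pi\alpha L)$. Both results rest on a log-concavity property of Dirichlet environments.
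\end{abstract}

\section{Introduction}

Few central limit theorems are known for nonreversible random walks in i.i.d.\ environment with zero speed. They hold for balanced environments \cite{Lawler}, where the walk is a martingale, and at weak isotropic disorder in dimension $d\ge3$ \cite{BK,SZ}; see also \cite{BZ}. Dimension $2$ is critical. Renormalization group computations \cite{DL,Fisher} predict that a weak isotropic disorder decays there like the inverse of the logarithm of the scale, and that the walk is diffusive. This decay is not summable over dyadic scales, so the prediction depends on a cancellation. The gradient part of the drift alone would make the walk subdiffusive \cite{BDG,ABK}, and the divergence-free part alone would make it superdiffusive \cite{TV}. We know of no published proof of the prediction, even at weak disorder.

Random walks in Dirichlet environment (RWDE) form the main family of nonreversible, nonbalanced walks for which nonperturbative results are available; see the survey \cite{survey}. A statistical invariance by time reversal gives transience for $d\ge3$ \cite{Sabot11} and directional transience for asymmetric weights \cite{ST}. In \cite{Sabot13}, Sabot showed that for $d\ge3$ the environment seen from the particle has an absolutely continuous invariant probability if and only if $\kappa>1$, where $\kappa$ is the trapping exponent of \cite{Tournier}. He proposed this as a first step toward functional central limit theorems. Such theorems have since been obtained in ballistic regimes \cite{BSS}. In the plane, with symmetric weights, this route is not expected to work: Perrel and Sabot \cite{PS} proved that a recurrent planar RWDE has no such invariant probability.

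In this paper we prove the quenched invariance principle on $\Z^2$, for equal weights, in the whole range $\kappa>1$. Our starting point is that the Dirichlet environment is log-concave in suitable coordinates, so that the mass of a family of excursions is concentrated as soon as its mean is large. We show that the mean mass $K(L)$ of the excursions of size $L$ tends to infinity, however strong the disorder. Then $1/K(L)$ serves as a small parameter, and we compute $K(2L)-K(L)$ to leading order. An exact identity gives the growth of the mean occupation density of the excursions. The two growth rates agree, which is the cancellation mentioned above, and the ratio of the two quantities converges to the diffusion constant.

Several ideas are borrowed. The change of variables of Section~3 is a nonsymmetric version of the one of Sabot, Tarr\`es and Zeng \cite{STZ} for the vertex reinforced jump process. Related identities for RWDE appear in \cite{PS}. Section~5 uses Russo's reflection argument \cite{Russo}, the simplest case of Fomin's inequalities \cite{Fomin}, and a subadditive quantity in the spirit of \cite{AS}.

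\section{Statement of the results}

Let $(e_1,e_2)$ be the canonical basis of $\Z^2$. Directed nearest-neighbor edges are written $e=(\ue,\oe)$. Fix $\alpha>0$ and let $(W_e)$ be, under $\P$, independent Gamma variables with shape $\alpha$ and scale $1$. Set
\[
\beta_x=\sum_{\ue=x}W_e,\qquad \omega(e)=W_e/\beta_{\ue}.
\]
The vectors $(\omega(e))_{\ue=x}$ are independent, with the Dirichlet law of parameters $(\alpha,\alpha,\alpha,\alpha)$. We write $P^\omega_x$ for the law of the Markov chain $(X_n)$ with transition probabilities $\omega$ started at $x$, and $\P_x=\E[P_x^\omega(\cdot)]$. Under $\P_x$ the walk picks an outgoing edge with probability proportional to $\alpha$ plus the number of its earlier traversals.

Let $G_D(x,y)$ be the quenched mean number of visits to $y$, starting from $x$, before leaving $D$. By \cite{Tournier} (see also \cite[Section~4]{survey}),
\begin{equation}\label{tournier}
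\E[G_D(0,0)^s]<\infty\ \text{ for all finite }D\quad\Longleftrightarrow\quad s<\kappa:=6\alpha .
\end{equation}

\begin{theorem}\label{T1}
Assume $\kappa>1$. There is $\sigma\in(0,\infty)$ such that, for $\P$-almost every $\omega$, the process $(X_{\lfloor nt\rfloor}/(\sigma\sqrt n))_{t\ge0}$ converges in law under $P_0^\omega$ to a standard planar Brownian motion.
\end{theorem}

The same convergence therefore holds for the reinforced walk. The critical nature of the dimension remains visible in the gambler's ruin problem. Let $H_L$ be the hitting time of the line $\{x_2=L\}$.

\begin{theorem}\label{T2}
For every $\alpha>0$, as $L\to\infty$,
\[
\P_{e_2}(H_L<H_0)\sim\frac{\log L}{2\pi\alpha L}.
\]
\end{theorem}

We now state the inequality behind both theorems. For $D\subset\Z^2$, let $\partial D$ be the outer vertex boundary. An \emph{excursion} of $D$ is a path $\gamma=(x_0,\dots,x_n)$, $n\ge2$, with $x_0,x_n\in\partial D$ and all other points in $D$. Its \emph{mass} is
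\[
\mu_D(\gamma)=W_{(x_0,x_1)}\prod_{i=1}^{n-1}\omega(x_i,x_{i+1}),
\]
and we write $\mu_D(F)=\sum_\gamma\mu_D(\gamma)F(\gamma)$. We call $F$ \emph{admissible} if, for some fixed $J\subset D$, the value $F(\gamma)$ depends only on $x_0$, on $x_n$, and on whether $\gamma$ visits $J$.

\begin{theorem}\label{T3}
If $D$ is finite and $F>-1$ is admissible, then
\[
\E\big[e^{-\mu_D(F)}\big]\le\exp\big(-\E\,\mu_D(\log(1+F))\big).
\]
\end{theorem}

\begin{remark}
A Gamma random measure would give equality. So $\mu_D$ is at least as concentrated as a Gamma measure with the same mean. The proof works on $\Z^d$ for arbitrary weights $(\alpha_1,\dots,\alpha_{2d})$.
\end{remark}

\begin{remark}
The proof of Theorem~\ref{T1} gives $\E\,G_{\{|x_2|<L\}}(0,0)\sim\log L/(\pi\sigma^2)$. For $\kappa\le1$ this expectation is infinite. We do not study the time scale of the walk in that case, and we do not treat unequal horizontal and vertical weights.
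\end{remark}

Throughout, $|\cdot|$ is the sup norm, $Q_\ell(x)=\{y:|y-x|<\ell\}$, $\bQ_\ell(x)=\{y:|y-x|\le\ell\}$ and $S_L=\{0<x_2<L\}$. The center is omitted when it is $0$. Constants $c,C>0$ may depend on $\alpha$ and change from line to line. We omit integer parts. A function on the lattice is \emph{harmonic} if it is harmonic for the walk in $\omega$. We use the maximum principle in the following form. If $u$ is bounded and harmonic on a subset $U$ of a strip, then each $y\in U$ is joined to $\partial U$ by a path on which $u\ge u(y)$. If $u$ is superharmonic, there is such a path on which $u\le u(y)$.

\section{Proof of Theorem \ref{T3}}

\emph{Step 1.} Let $E_D$ be the set of edges with an endpoint in $D$. For $V\in(0,\infty)^{E_D}$ and $\varphi:D\cup\partial D\to\R$, set $V^\varphi_e=V_e\,e^{\varphi(\oe)-\varphi(\ue)}$. Note that $\prod V_e^\varphi=\prod V_e$. Let $\chi(V)=\prod_{x\in D}\mathfrak n(\log V_{(x,x+e_1)})$, where $\mathfrak n$ is the standard Gaussian density. When $\varphi$ ranges over the functions vanishing on $\partial D$, we have $\int\chi(W^{-\varphi})\,d\varphi=1$. We insert this integral in the law of $W$ and put $W=V^\varphi$. Since $\mu_D(1)$ is the sum of $W_e$ over the edges entering $D$, the law of $W$ is the image of
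\begin{equation}\label{density}
C\,\chi(V)\prod_{e\in E_D}V_e^\alpha\ \exp\Big(-\sum_{x\in D}\beta_x-\mu_D(1)\Big)\,d\log V\,d\varphi .
\end{equation}

Fix $V$ and regard it as a matrix indexed by $D$. The definition of $\beta$ reads $(\beta-V)e^\varphi=\eta$, where $\eta_x=\sum_{y\in\partial D}V_{(x,y)}$. Hence $\varphi\mapsto\beta$ is a bijection from $\R^D$ onto the set of positive $\beta$ for which $\beta^{-1}V$ has spectral radius less than $1$. Its Jacobian matrix is $-(\beta-V^\varphi)$, so $d\varphi=d\beta/\det(\beta-V)$. Moreover $\mu_D(\gamma)$ is the product of $V$ over the edges of $\gamma$, divided by the product of $\beta$ over its inner points.

\emph{Step 2.} Number the points of $D$ from $1$ to $n$, with those of $J$ last. Gaussian elimination defines $V^{(0)}=V$ and
\[
p_k=\beta_k-V^{(k-1)}_{kk},\qquad V^{(k)}_{xy}=V^{(k-1)}_{xy}+V^{(k-1)}_{xk}V^{(k-1)}_{ky}/p_k ,
\]
for $x,y\in\{k+1,\dots,n\}\cup\partial D$. Here $V^{(k)}_{xy}$ is the total weight of the paths from $x$ to $y$ with inner points in $\{1,\dots,k\}$. The condition on the spectral radius holds if and only if all pivots $p_k$ are positive. The map $\beta\mapsto p$ is triangular with Jacobian $1$, and $\det(\beta-V)=\prod p_k$. Therefore
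\[
d\varphi=\prod_k d\log p_k,\qquad p\in(0,\infty)^n .
\]
By the recursion, each $V^{(k)}_{xy}$ is a polynomial in $V$ and $1/p$ with nonnegative coefficients. The same holds for the mass of the excursions from $x$ to $y$ that avoid $J$, and for the mass of those that visit $J$. Also $\beta_k=p_k+V^{(k-1)}_{kk}$. All these quantities are thus sums of exponentials of linear forms in $(\log V,\log p)$.

\emph{Step 3.} Let $Z_1,Z_2,\dots$ be the masses just listed, so that $\mu_D(1)=\sum Z_i$. If we replace $\mu_D(1)$ by $\sum e^{s_i}Z_i$ in \eqref{density}, the integrand is jointly log-concave in $(s,\log V,\log p)$. By Pr\'ekopa's theorem \cite{Prekopa}, marginals of log-concave functions are log-concave. So
\[
s\mapsto\log\E\exp\Big(-\sum_i(e^{s_i}-1)Z_i\Big)
\]
is concave. It lies below its tangent at $0$, which is $-\sum s_i\E Z_i$. This is Theorem~\ref{T3}. \qed

\medskip
Applying the theorem to $tF$ with $|t|\max|F|\le1/2$, we get, for admissible $F$ and all $q\ge1$,
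\begin{equation}\label{var}
\Var\mu_D(F)\le\E\mu_D(F^2),\qquad
\|\mu_D(F)-\E\mu_D(F)\|_q\le C_q\Big(\sqrt{\E\mu_D(F^2)}+\max|F|\Big).
\end{equation}
Let $Z$ be the mass of an admissible event and $m=\E Z$. Then $\E e^{-\lambda Z}\le(1+\lambda)^{-m}$ for $\lambda>-1$. Taking $\lambda=1/\eps$ and $\lambda=-1/2$ gives
\begin{equation}\label{tails}
\P(Z\le\eps m)\le(e\eps)^m,\qquad\P(Z\ge tm)\le(2e^{-t/2})^m .
\end{equation}

We shall also need three identities. For a function $f$ on $\partial D$ we write $\nabla f(\gamma)=f(x_n)-f(x_0)$. We set $z_D(y)=\mu_D(\text{number of visits to }y)$.

\begin{lemma}\label{ident}
Let $D$ be finite.

(i) An excursion and its time reversal have the same mean mass. In particular, $\E\mu_D(\text{visit }J)$ is nonincreasing in $D\supset J$.

(ii) We have $\E\mu_D(\nabla f)=0$ and $\E[\mu_D(\nabla f)^2]=\E\mu_D((\nabla f)^2)$. Let $\theta$ be antisymmetric on $E_D$ with zero divergence on $D$, and $X=\sum_e\theta(e)\log W_e$. Let $Y\in L^2$ be a function of $(\beta_x)_{x\in D}$ and of the products of $W$ along closed paths in $D$. Then, for any extension of $f$ to $D$,
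\[
\E[(X-Y)\mu_D(\nabla f)]=\sum_{e\in E_D}\theta(e)\big(f(\oe)-f(\ue)\big).
\]

(iii) If $1\le q<\kappa$, then $\E z_D(y)=4\alpha-1+\E G_D(y,y)$ and $\|z_D(y)\|_q\le C_q\|G_D(y,y)\|_q$.
\end{lemma}

\begin{proof}
(i) This is the time reversal property of \cite{Sabot11,ST}. If $\gamma$ uses each edge $e$ exactly $N_e$ times and each $x\in D$ exactly $N_x$ times, then $\E\mu_D(\gamma)=\prod_e(\alpha)_{N_e}/\prod_x(4\alpha)_{N_x}$, with rising factorials. This is invariant under reversal. It follows that $\E\mu_D(\text{visit }J)$ is the mean mass of the excursions of $D\setminus J$ from $J$ to $\partial D$, which decreases with $D$.

(ii) The right-hand side, which we call $a$, does not depend on the extension. Choose the extension with $f(x)=f(x+e_1)$ for $x\in D$. The change of variables $V\mapsto V^{tf}$ at fixed $p$ preserves $\chi$, $\prod V_e$, $\beta$ and $Y$. It multiplies $\mu_D(\gamma)$ by $e^{t\nabla f(\gamma)}$, and it adds $ta$ to $X=\sum\theta(e)\log V_e$. So
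\[
\E\big[\Psi(X-Y+ta)\,e^{-\mu_D(e^{t\nabla f}-1)}\big]=\E\,\Psi(X-Y).
\]
Take $\Psi=1$ and $\Psi(x)=x$, and expand at $t=0$. This is allowed since $\mu_D(1)$ has exponential moments.

(iii) Number $y$ last and write $p=p_n$, $G=G_D(y,y)$, $m=\mu_D(\text{visit }y)$. Then $\beta_y=p+\Lambda$, $G=1+\Lambda/p$, $m=\Lambda'/p$ and $z_D(y)=mG$, where $\Lambda,\Lambda'$ do not depend on $p$. Given the other variables, $\log p$ has density proportional to $e^{-p-m}$. Hence $\E[mF]=\E[pF]-\E[p\,\partial_pF]$. The choice $F=G$ gives the identity. The choice $F=G^qm^{q-1}$ gives $\E z_D(y)^q\le\E[(\beta_y+(2q-1)G)z_D(y)^{q-1}]$, and we conclude by H\"older's inequality.
\end{proof}

A strip is an increasing union of rectangles. The mass of the excursions between the far ends of these rectangles and a fixed finite set tends to $0$ in $L^1$ by (i), hence in every $L^q$. So \eqref{var}, \eqref{tails}, (i) and the first two identities of (ii) also hold in strips, for bounded functions carried by the excursions that meet a finite set. Part (iii) holds in a strip as soon as $G_D(y,y)\in L^{q'}$ for some $q'>q$.

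\section{Proof of Theorem \ref{T2}}

For $y$ on the line $\{x_2=L\}$, let $\nu_L(y)$ be the mass of the excursions of $S_L$ from $\{x_2=0\}$ to $y$, with $\nu_1(y)=W_{(y-e_2,y)}$. By translation invariance,
\[
k(L):=\E\nu_L(y)=\alpha\,\P_{e_2}(H_L<H_0).
\]
We set $K(L)=Lk(L)$. Theorem~\ref{T2} will follow from the next two propositions.

\begin{proposition}\label{increment}
As $L\to\infty$ along powers of $2$,
\[
K(2L)=K(L)+\frac{\log2}{2\pi}+O(K(L)^{-c}).
\]
\end{proposition}

\begin{proposition}\label{soft}
(i) $K(L)\to\infty$.

(ii) There are events $\mathcal B_N$ with $\P(\mathcal B_N)\to1$ and the following property. Let $\omega_N\in\mathcal B_N$ and $y_N/N\to y$. Under $P^{\omega_N}_{y_N}$ there are increasing stopping times $(T_j)$, between which the walk moves by $o(N)$, and numbers $n_N$, such that $X_{T_{\lfloor n_Nt\rfloor}}/N$ converges in law to Brownian motion started at $y$.
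\end{proposition}

Proposition~\ref{soft} is proved in Section~5, by different methods. It implies that quenched hitting probabilities for rectangles of size of order $N$ converge in probability to their Brownian values, uniformly in the starting point. We now derive some consequences, and then prove Proposition~\ref{increment}. The facts up to and including Lemma~\ref{chain} do not use Proposition~\ref{soft}.

Let $D$ be a rectangle or a strip, and let $y\in D$ be at distance $d>\rho$ from $\partial D$. Compare $D$ with the half-plane bounded by its nearest side. Lemma~\ref{ident}(i) gives
\begin{equation}\label{basic}
\E\mu_D(\text{visit }\bQ_\rho(y))\ge2\rho\,k(d).
\end{equation}

Set $b=2^{11}$ and $\A_\ell=Q_{b\ell}\setminus\bQ_\ell$. A \emph{crossing} is a path from $\bQ_\ell$ to $\partial Q_{b\ell}$. We say that $\A_\ell$ is \emph{$t$-good} if, for any two crossings $\Lambda,\Lambda'$, there is a point of $\Lambda'$ from which the walk hits $\Lambda$ before leaving $\A_\ell$ with probability at least $t$. This depends only on the environment in $\A_\ell$. By the minimum principle it implies that
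\begin{equation}\label{hit}
P^\omega_y(\text{hit }\Lambda\text{ before leaving }Q_{b\ell})\ge t\quad\text{for all }y\in\bQ_\ell\text{ and all crossings }\Lambda .
\end{equation}
By the maximum principle, \eqref{hit} gives the Harnack inequality $\min_{\bQ_\ell}u\ge t\max_{\bQ_\ell}u$ for $u\ge0$ harmonic on $Q_{b\ell}$.

The rectangle $(-7w,7w)\times(0,w)$ is \emph{$t$-open} if, from some point with $x_1\le-5w$, the walk leaves it by the right side with probability at least $t$. This notion is transported by lattice isometries.

\begin{lemma}\label{chain}
Let $\ell\le w\le170\ell$. Suppose that the sixteen images of $(-7w,7w)\times(w,2w)$ and $(-7w,7w)\times(3w,4w)$ under the symmetries of the square are $t$-open. Then $\A_\ell$ is $t^6$-good.
\end{lemma}

\begin{proof}
We call the two types of rectangles inner and outer. Let $h$ be the probability of hitting $\Lambda$ before leaving $\A_\ell$. By the maximum principle, a $t$-open rectangle contains a path from abscissa $-5w$ to the right side, from each point of which the walk exits by the right side with probability at least $t$. A \emph{transversal} is a path joining the two long sides. If $h\ge s$ on a transversal lying at abscissas $\ge a$, then $h\ge ts$ on the former path up to abscissa $a$.

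Every crossing contains a transversal of an inner rectangle, lying between abscissas $\pm2w$. Say that for $\Lambda$ it is the upper one. Then $h\ge t$ on a path of this rectangle from $x_1=-5w$ to $x_1=-2w$. This path contains a transversal of the left outer rectangle, so $h\ge t^2$ on a path of the latter from $x_2=-5w$ to $x_2=w$. This gives transversals of both lower rectangles at $x_1\le-3w$. In each of them we get a path from $x_1=5w$ to $x_1=-3w$ on which $h\ge t^3$. After three more turns, every inner rectangle contains a path spanning the abscissas $[-2w,2w]$ on which $h\ge t^6$. One of these paths meets $\Lambda'$.
\end{proof}

\begin{lemma}\label{conseq}
(a) $K$ is slowly varying.

(b) Let $q_{H,t}$ be the maximum, over $y\in S_H$ with $0\le y_1<H$, of the quenched probability of moving horizontally by $tH$ before leaving $S_H$. Then $\E q_{H,t}\le Ce^{-ct}$. Moreover, let $L$ be a power of $2$ and let $\Delta_1$ be the horizontal displacement of an excursion. Then
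\[
\E\mu_{S_L}(\Delta_1^2\,;\,x_0=0)\le CLK(L).
\]

(c) For large $\ell$ and all $t>0$, $\P(\A_\ell\text{ is not $t$-good})\le(Ct)^{cK(\ell)}$.

(d) For every $\eps>0$, if $\rho\le d/2$ is large, the left side of \eqref{basic} is at least $c_\eps K(d)(\rho/d)^\eps$, provided this number is at least $1$.
\end{lemma}

\begin{proof}
(a) For $\lambda>1$ we have $Lk(\lambda L)=\E\sum_{0\le y_1<L}\nu_L(y)P_y^\omega(H_{\lambda L}<H_0)$. The probabilities tend to $1/\lambda$, and $\nu_L([0,L))/K(L)$ is bounded in $L^2$ by \eqref{var}. So $k(\lambda L)/k(L)\to1/\lambda$.

(b) Cut $S_H$ into windows of width $2H$. Independently for each window, with $\P$-probability at least $c$, the walk started anywhere on the middle column leaves the strip before leaving the window with probability at least $c$. This follows from Proposition~\ref{soft} for large $H$ and is clear for bounded $H$. The first bound follows.

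Consider next an excursion that returns to its starting line with maximal height in $[H,2H)$, or that crosses the strip, in which case we put $H=L/2$. If $|\Delta_1|\ge tH$, then the excursion or its reversal moves horizontally by $tH/4$ after its first visit to height $H$. By Lemma~\ref{ident}(i), translation invariance and Cauchy--Schwarz, these excursions have mean mass at most $Ck(H)e^{-ct}$ per site. We sum $H^2k(H)$ over dyadic $H\le L$ and use (a).

(c) Let $R=(-7\ell,7\ell)\times(0,\ell)$ and $J=\bQ_{\ell/4}((-6\ell,\ell/2))$. Let $Z=\mu_R(\text{visit }J)$, and let $Z'$ be the part of this mass that ends on the right side. The ratio $Z'/Z$ is an average over $J$ of the probability of exiting by the right side, so $R$ is $Z'/Z$-open. By \eqref{basic}, $\E Z\ge cK(\ell)$. By Proposition~\ref{soft}, $Z'\ge cZ$ with probability close to $1$, so $\E Z'\ge c\E Z$. Now \eqref{tails} gives $\P(Z'/Z<t)\le(Ct)^{cK(\ell)}$, and we apply Lemma~\ref{chain}.

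(d) Call the left side $m(\rho)$. Then $m(d/2)\ge K(d)$. Fix $M$. For large $\rho$, with $\P$-probability close to $1$, the walk from any point of $\bQ_\rho(y)$ hits $\bQ_{\rho/M}(y)$ before leaving $Q_{2\rho}(y)$ with probability at least $c/\log M$. Together with \eqref{tails}, this gives $m(\rho/M)\ge c\,m(\rho)/\log M$ whenever $m(\rho)\ge1$. We take $M$ large and iterate.
\end{proof}

Propositions~\ref{increment} and~\ref{soft}(i) give $K(L)\sim\log L/(2\pi)$ along powers of $2$. Lemma~\ref{conseq}(a) extends this to all $L$, which is Theorem~\ref{T2}.

\begin{proof}[Proof of Proposition \ref{increment}]
There are four steps. The first gives quantitative homogenization. The second shows that fluctuations are linear, to leading order, in a coarse-grained drift. The third identifies the variance of this drift, and the fourth computes the increment.

We write $K=K(L)$ and fix an arbitrarily large $A$. A \emph{scale} is an integer in $[K^{-A}L,K^AL]$, and all points lie within $K^AL$ of the origin. By Lemma~\ref{conseq}(a), scales tend to infinity and satisfy $K(\ell)=K^{1+o(1)}$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(K^{-n})$ for every $n$. We write $U\prec a$ if $\|U\|_q=O(K^\eps a)$ for all $q$ and $\eps>0$. Such a bound is preserved under maxima over a number of terms polynomial in $K$.

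\medskip\emph{Step 1.} We prove the following estimates.

\begin{lemma}\label{quant}
(i) W.o.p., for all points $x$ and scales $r\le\ell$, the walk started in $\bQ_r(x)$ leaves $Q_\ell(x)$ without meeting a given path from $\bQ_r(x)$ to $\partial Q_\ell(x)$ with probability at most $C(r/\ell)^c$. In particular $\osc_{\bQ_r(x)}u\le C(r/\ell)^c\osc_{\bQ_\ell(x)}u$ for $u$ harmonic on $Q_\ell(x)$, and the Harnack inequality holds at every scale.

(ii) Let $D$ be a rectangle or a strip, and let $u$ be the harmonic extension of a bounded deterministic function $F$ on $\partial D$. Then $\max_y|u(y)-\E u(y)|\prec K^{-1/2}\osc F$, where $y$ ranges over the points whose distance to $\partial D$ is a scale.

(iii) There is $c_1>0$ such that, for each scale $\ell_0$, the following holds w.o.p. Let $U\subset\R^2$ be open and contained in a horizontal strip of height $\ell_0$, and let $x$ be a lattice point of $U$. Let $u$ be harmonic at the lattice points of $U$, let $w$ be harmonic on $U$ in the usual sense, and suppose $|u|,|w|\le1$. If $|u-w|\le\eps$ at the lattice points of $U$ within $K^{-c_1}\ell_0$ of $\partial U$ and within $K\ell_0$ of $x$, then $|u(x)-w(x)|\le\eps+K^{-c_1}$.
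\end{lemma}

For (i), Lemma~\ref{conseq}(c) shows that w.o.p.\ all the annuli centered on a fine grid, with inner radius a power of $b$ in the range of scales, are $c$-good. We then use \eqref{hit} in nested annuli.

For (ii), assume $0\le F\le1$. Let $J=\bQ_\rho(y)$, with $\rho/L$ a negative power of $K$ so small that $\osc_Ju\le1/K$ w.o.p. The mass $Z=\mu_D(\text{visit }J)$ has mean at least $K^{1-o(1)}$, by Lemma~\ref{conseq}(d). Let $Z_F=\mu_D(F(x_n);\text{visit }J)$. The ratio $Z_F/Z$ is an average of $u$ over $J$, and by \eqref{var} and \eqref{tails} it differs from $\E Z_F/\E Z$ by $\prec K^{-1/2}$. This gives the bound for one point, and (i) reduces the maximum to a net.

For (iii), let $\Pi_y$ be the quenched exit law of $Q_\ell(y)$ from $y$, and $\overline\Pi_y=\E\Pi_y$. Then $\overline\Pi$ is the kernel of a random walk with symmetric steps and covariance $(v/2)\mathrm{Id}$, where $\ell^2\le v\le2\ell^2$. Cut $\partial Q_\ell(y)$ into $K^{1/4}$ equal arcs $I$. By (ii), $\eta(y):=\sum_I|\Pi_y(I)-\overline\Pi_y(I)|\prec K^{-1/4}$. For any function $u$,
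\begin{equation}\label{arcs}
|(\Pi_y-\overline\Pi_y)u|\le\eta(y)\max|u|+2\max_I\osc_Iu .
\end{equation}
Take $\ell=\ell_0/M$. Run the $\overline\Pi$-walk from $x$ until it comes within $M^{-1/4}\ell_0$ of $\partial U$, or moves by $K\ell_0/2$. The second event has negligible probability. The walk makes $O(M^2)$ steps on average. At each step the mean of $w$ changes by $O(M^{-9/4})$, by Taylor's formula. The mean of $u$ changes by at most $\eta(y)+K^{-c}$, by \eqref{arcs} and (i). The mean sum of $\eta$ along the walk, continued until its height has changed by $\ell_0$, does not depend on $U$ and is $\prec M^2K^{-1/4}$. Taking for $M$ a small power of $K$ proves (iii) on a fine net of points $x$, and (i) extends it to all $x$. This proves Lemma~\ref{quant}.

Applying (iii) in $Q_{\ell/2}(y)$, where $u$ is H\"older continuous by (i), we get the following. For fixed $\delta>0$, w.o.p., every $u$ harmonic on $Q_\ell(y)$ satisfies
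\begin{equation}\label{lip}
\osc_{\bQ_{\delta\ell}(y)}u\le C\delta\,\osc_{\bQ_\ell(y)}u,
\end{equation}
with $C$ independent of $\delta$.

\medskip\emph{Step 2.} Let $H\in\{L,2L\}$ and $1\le\lambda\le K$. Let $\phi:\R\to[-1,1]$ satisfy $|\phi'|\le\lambda/L$ and $|\phi''|\le(\lambda/L)^2$. Let $u$ be the bounded harmonic function on $S_H$ equal to $0$ on the lower line and to $\phi$ on the upper line. Let $\bar u$ solve the same Dirichlet problem in $\R^2$, and put $f=u-\E u$.

By Lemma~\ref{quant}(i), at distance $d$ from the boundary, $u$ is w.o.p.\ within $C\lambda(d/L+K^{-A})^c$ of the nearest boundary value. So parts (ii) and (iii) give $\max|f|\prec\lambda K^{-1/2}$ and $|\E u-\bar u|\le C\lambda K^{-c}$. We claim that, for $y$ at distance $d$ from the boundary and for scales $r\le d/2$,
\begin{equation}\label{reg}
f(y)\prec\lambda K^{-1/2}(d/L+1/K)^c,\qquad\osc_{\bQ_r(y)}f\prec K^{-1/2}(r/d)^{3/4}.
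\end{equation}
In a rectangle $R\subset S_H$, write $u=u_1+u_2$, where $u_1$ and $u_2$ are the harmonic extensions of $\E u$ and $f$ from $\partial R$. Then $f=(u_1-\E u_1)+(u_2-\E u_2)$, and $u_1-\E u_1\prec K^{-1/2}\osc_{\partial R}\E u$.

For the first bound we may assume that $d$ is a scale. We take $R=S_H\cap Q_{\sqrt{dL}}(y)$. Then $\osc_{\partial R}\E u\le C\lambda(d/L)^c$. Also $|u_2(y)|\le C(d/L)^c\max|f|$ w.o.p., because $f=0$ on $\partial S_H$.

For the second bound we take $R=Q_r(y)$ and set $o(r)=\|\osc_{\bQ_r(y)}f\|_q$. Fix $\delta$ small. By \eqref{lip}, $\osc_{\partial R}\E u\le C(r/d)^{0.9}$, and
\[
o(\delta r)\le K^{\eps-1/2}(r/d)^{0.9}+\delta^{0.9}o(r).
\]
We iterate from $r=d/2$. This proves \eqref{reg}.

Let now $M$ be a small power of $K$ and $\ell=L/M$. With $\Pi$ and $v$ as in Step~1, define the drift
\[
\xi(y)=\frac4v\sum_{y'}\Pi_y(y')(y'-y),\qquad\text{and set}\qquad\xi(\zeta)=\sum_y\xi(y)\cdot\zeta(y)
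\]
for a vector field $\zeta$. The field $\xi$ is stationary and centered, has range of dependence $2\ell$, and $\xi(y)\prec K^{-1/2}/\ell$. By symmetry, $\sum_y\Cov(\xi(0),\xi(y))=s\,\mathrm{Id}$ for some number $s$. Writing $|\cdot|_2$ for the $\ell^2$ norm, we get
\begin{equation}\label{white}
\begin{gathered}
\|\xi(\zeta)\|_2\le K^{\eps-1/2}|\zeta|_2,\\
\big|\Cov(\xi(\zeta),\xi(\zeta'))-s\langle\zeta,\zeta'\rangle\big|\le K^{\eps-1}|\zeta|_2\max_{|z|\le2\ell}|\zeta'(\cdot+z)-\zeta'|_2 .
\end{gathered}
\end{equation}
Let $g_D$ be the Green function of $-\Delta$ in the planar domain corresponding to $D$. In lattice sums we give it the value $0$ on the diagonal. We show that, with errors measured in $L^2$,
\begin{align}
f(x)&=\xi\big(g_{S_H}(x,\cdot)\nabla\bar u\big)+O(\lambda^CK^{-1/2-c}),\label{lin1}\\
\nu_L(\phi)-\E\nu_L(\phi)&=K\,\xi\big((1-y_2/L)\nabla\bar u\,\mathbf 1_{S_L}\big)+O(\lambda^CK^{1/2-c}).\label{lin2}
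\end{align}
In \eqref{lin2} we take $H=L$ and assume that $\phi$ is supported in $[-\lambda L,\lambda L]$.

To prove \eqref{lin1}, put $\delta=M^{-1/4}$. We may assume that $x$ is at distance at least $\sqrt\delta L$ from the boundary, since otherwise both sides are small by \eqref{reg} and \eqref{white}. Let $\Psi$ be obtained from $g_{S_H}(x,\cdot)$ by averaging $x$ smoothly over a disc of radius $\delta L$, and cutting off smoothly between distances $\delta L$ and $2\delta L$ from the boundary. Then $-\Delta\Psi$ is the sum of a probability density near $x$ and a term of total variation $O(1)$ near the boundary. By \eqref{reg}, $\sum_yf(-\Delta\Psi)$ differs from $f(x)$ by $\prec\lambda K^{-1/2}\delta^c$. By Taylor's formula we may replace $-\Delta\Psi$ by $\frac4v(I-\overline\Pi)\Psi$, with an error $\prec\lambda K^{-1/2}/(\delta^3M)$. Since $\overline\Pi$ is symmetric, it remains to evaluate $\frac4v\sum_y\Psi\,(I-\overline\Pi)f$.

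On the support of $\Psi$ we have $u=\Pi u$. Let $\bar u_y$ be $\bar u$ minus its affine approximation at $y$. Then $(I-\overline\Pi)f(y)$ is the centered version of
\[
(\Pi_y-\overline\Pi_y)f+(\Pi_y-\overline\Pi_y)(\E u-\bar u)+(\Pi_y-\overline\Pi_y)\bar u_y+\frac v4\,\xi(y)\cdot\nabla\bar u(y).
\]
The first two terms are $\prec\lambda K^{-1/2-c}$, with $c$ independent of $M$. This follows from \eqref{arcs} and \eqref{reg} for the first, and from Lemma~\ref{quant}(ii) for the second. Their total weight is $O(M^2)$, so they are negligible if $M$ is a small enough power of $K$. The third term is centered, has range $2\ell$, and is $\prec K^{-1/2}(\delta M)^{-2}$. Since $|\Psi|_2\le CL$, it contributes at most $K^{\eps-1/2}/(\delta^2M)$ in $L^2$. The last term gives $\xi(\Psi\nabla\bar u)$. By \eqref{white} we may replace $\Psi$ there by $g_{S_H}(x,\cdot)$. This proves \eqref{lin1}.

To prove \eqref{lin2}, let $\delta_0$ be a dyadic number close to a small negative power of $K$. Put $\nu_0=\nu_{\delta_0L}$ and $k_0=k(\delta_0L)$. The proof of Lemma~\ref{conseq}(a), with Lemma~\ref{quant}(ii), shows that $K(2r)/K(r)=1+O(K^{\eps-1/2})$ at each scale $r$. So $k_0\delta_0L=K(1+O(K^{-1/3}))$. By the Markov property,
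\[
\nu_L(\phi)=\nu_0(u)=\nu_0(\E u)+(\nu_0-k_0)(f)+k_0\sum_{x_2=\delta_0L}f(x).
\]
By Lemma~\ref{conseq}(b), only the points with $|x_1|\le(\lambda+K^\eps)L$ matter. On this line $|\E u|\le\delta_0+C\lambda K^{-c}$. So the first term has variance $O(\lambda^C\delta_0K^{1+\eps})$ by \eqref{var}. In the second term we replace $f$ by a constant on intervals of length $K^{-1/4}L$. By \eqref{var} and \eqref{reg}, this term is $O(\lambda^C\delta_0^{-C}K^{1/2-c})$. In the third term we use \eqref{lin1}, with an error of the same form. Finally $\int g_{S_L}((x_1,\delta_0L),y)\,dx_1$ equals $\delta_0L(1-y_2/L)$ for $y_2\ge\delta_0L$, and is at most $\delta_0L$ otherwise. This gives \eqref{lin2}.

\medskip\emph{Step 3.} We show that
\begin{equation}\label{s}
s=\frac{2+O(K^{-c})}K.
\end{equation}
Let $\phi(x)=\phi_0(x/(\lambda L))$, where $\phi_0$ is a fixed smooth function supported in $[-1,1]$. Let $F$ equal $\phi$ on the upper line of $S_L$ and $0$ on the lower line. Let $\nu'_L$ be the analogue of $\nu_L$ for downward crossings. Then
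\[
\mu_{S_L}(\nabla F)=\nu_L(\phi)-\nu'_L(\phi)+\mu_{S_L}(F').
\]
Here $F'$ vanishes unless the excursion starts from the upper line, and is then the difference of the values of $\phi$ at the abscissas of its last and first points. By Lemma~\ref{conseq}(b), $\E\mu_{S_L}(F'^2)\le CK/\lambda$. So Lemma~\ref{ident}(ii) and \eqref{var} give
\[
\Var\big(\nu_L(\phi)-\nu'_L(\phi)\big)=2K\lambda\,(1+O(1/\lambda))\int\phi_0^2 .
\]
By \eqref{lin2} and its mirror image, this difference equals $K\xi(\zeta)+O(\lambda^CK^{1/2-c})$, where $\zeta$ is within $O(\lambda^{-1/2})$ of $L^{-1}\phi(y_1)\mathbf 1_{S_L}e_2$ in $\ell^2$. By \eqref{white}, its variance is therefore
\[
K^2s\lambda\,(1+O(1/\lambda))\int\phi_0^2+O(\lambda^CK^{1-c}).
\]
Taking for $\lambda$ a small power of $K$ gives \eqref{s}.

\medskip\emph{Step 4.} Let $h(y)=P^\omega_y(H_{2L}<H_0)$, $f=h-\E h$ and $z=(0,L)$. By symmetry, $\E h=1/2$ on the line $\{x_2=L\}$. Since $k(2L)=\E[\nu_L(z)h(z)]$, we have the exact formula
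\[
K(2L)-K(L)=2L\,\Cov(\nu_L(z),f(z)).
\]
Let $\phi$ be an even smooth mollifier of width $L/\lambda$ and integral $1$. By stationarity, replacing $\nu_L(z)$ by $\nu_L(\phi)$ changes the right-hand side by
\[
2\,\E\sum_{0\le y_1<L}(\nu_L(y)-k(L))\,(f-\phi*f)(y).
\]
We expand $f-\phi*f$ in the Haar basis, down to intervals of length $L/K$. At level $j$ there are $2^j$ intervals. On each of them $\nu_L-k(L)$ has mass at most $(2^{-j}K)^{1/2}$ in $L^2$, by \eqref{var}. The increment of $f-\phi*f$ is $\prec K^{-1/2}\min(2^{-j},1/\lambda)^{3/4}$, by \eqref{reg}. The remainder is $\prec K\cdot K^{-1/2}K^{-3/4}$. The total error is thus $O(K^\eps\lambda^{-1/4})$.

We now apply \eqref{lin2} to a multiple of $\phi$, and \eqref{lin1} to $h$, whose continuous counterpart is $y_2/(2L)$. By \eqref{white} and \eqref{s}, after rescaling to $L=1$,
\[
K(2L)-K(L)=2\int_{S_1}(1-y_2)\,\partial_2\bar u(y)\,g_{S_2}(z,y)\,dy+O(K^\eps\lambda^{-1/4}+\lambda^CK^{-c}).
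\]
Here $\bar u$ is the harmonic extension of $\phi$. The Fourier transforms in $y_1$ of $\bar u$ and $g_{S_2}(z,\cdot)$ are
\[
\hat\phi(p)\,\frac{\sinh py_2}{\sinh p}\qquad\text{and}\qquad\frac{\sinh py_2}{2p\cosh p}.
\]
With $q=2p$, the main term is therefore
\[
\frac1{2\pi}\int_0^\infty\hat\phi(q/2)\,\frac{\sinh q-q}{q^2\sinh q}\,dq .
\]
Replacing $\hat\phi$ by $1$ costs $O(1/\lambda)$. The remaining fraction equals $2\sum_{n\ge1}(-1)^{n+1}/(q^2+\pi^2n^2)$, and its integral is $\log2$. We conclude by taking for $\lambda$ a small power of $K$.
\end{proof}

\section{Proof of Proposition \ref{soft}}

The proof has four steps. The first bounds $K$ from below by the inverse of a subadditive quantity $r_n$. The second gives a Harnack inequality at most scales. The third deduces that $r_n\to0$, and the fourth proves the convergence by an induction on scales. From Section~4 we use only \eqref{basic}, \eqref{hit} and Lemma~\ref{chain}.

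\medskip\emph{Step 1.} A \emph{block} is a square $B=x+[0,n)^2$. Its edges are the $(y,y+e_i)$ with $y\in B$, $i=1,2$, and their reversals. Disjoint blocks have disjoint sets of edges. Let $\I_B$ be the $\sigma$-field generated by the products of $W$ along closed paths made of edges of $B$, and by the $\beta_y$ such that all edges at $y$ are edges of $B$. It increases with $B$. Set
\[
X_{B,i}=\sum_{y\in B}\log\frac{W_{(y,y+e_i)}}{W_{(y+e_i,y)}},\qquad Y_{B,i}=X_{B,i}-\E[X_{B,i}\mid\I_B],\qquad r_n=n^{-2}\,\E Y_{B,2}^2 .
\]
Let a block $B'$ of side $n'$ be tiled by blocks $B$ of side $n$, and let $F=\sum_BY_{B,2}$. Then $Y_{B',2}=F-\E[F\mid\I_{B'}]$. Hence
\begin{equation}\label{subadd}
\E\big[\E[F\mid\I_{B'}]^2\big]=n'^2(r_n-r_{n'}),
\end{equation}
and $r_n$ decreases along powers of $2$ to a limit $r\ge0$.

We apply Lemma~\ref{ident}(ii) in $D=[1,N]\times[1,L-1]$. We take $f(x)=x_2$, and $\theta=\pm1$ on vertical edges and $0$ on horizontal ones. We take $Y=\sum_B\E[X_{B,2}\mid\I_B]$, summed over the blocks of a tiling whose edges lie inside $D$. Then $\E(X-Y)^2\le NLr_n+Cn(N+L)$ and $\E\mu_D((\nabla f)^2)\le2NL^2k(L)+CL^3$. By Cauchy--Schwarz, their product is at least $(2NL)^2$. Letting $N\to\infty$ gives
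\begin{equation}\label{CR}
K(L)\ge\frac2{r_n+Cn/L}.
\end{equation}
In particular $K(L)\ge c$, and part (i) of the proposition will follow from $r=0$.

\medskip\emph{Step 2.} Let $\bar k(\ell)$ be $\alpha$ times the annealed probability that the walk from $e_2$ reaches distance $\ell$ from the origin before time $H_0$. It is nonincreasing, and $\bar k(\ell)\ge k(\ell)\ge c/\ell$. Call an index $i$ \emph{regular} if $\bar k(b^{i+1})\ge b^{-100}\bar k(b^i)$. The other indices have upper density at most $1/100$. We show that for every $\delta>0$ there is $t>0$ such that
\begin{equation}\label{RSW}
\P(\A_{b^i}\text{ is $t$-good})\ge1-\delta\quad\text{for all regular }i .
\end{equation}
By Lemma~\ref{chain}, it suffices to find one $w\in[\ell,170\ell]$, where $\ell=b^i$, for which a rectangle of width $w$ is $t$-open with probability close to $1$ when $t$ is small.

Put $\bar K=\ell\bar k(\ell)\ge c$. In a rectangle with sides $O(\ell)$, the excursions that go to distance $\ell$ from their starting point have mean mass at most $C\bar K$. By \eqref{tails}, an admissible mass with mean at least $c\bar K$ exceeds $\eps\bar K$ with probability close to $1$ when $\eps$ is small. We write $R(I\to J)$ for the mass of the excursions of $R$ from $I$ to $J$. Let
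\begin{gather*}
I_j=[(j-1)\ell,(j+1)\ell]\times\{0\},\\
R=(-170\ell,170\ell)\times(0,170\ell),\qquad R_0=(-6\ell,6\ell)\times(0,168\ell),
\end{gather*}
and let $O$ be the union of the upper and lateral sides of $R$. Regularity gives $\E R(I_0\to O)\ge c\bar K$. We sort these excursions by the side through which they first leave $R_0$.

Suppose that the upper side carries half of the mean mass. Then $\E R_0(I_0\to\text{top})\ge c\bar K$, while the mean mass from $I_0$ that reaches height $\ell$ is at most $C\bar K$. So with probability close to $1$ there is a point at height $\ell$ from which the walk leaves $R_0$ by the top with probability at least $t$. We may take $w=12\ell$.

Otherwise, by symmetry, the right side carries a quarter of the mean mass. Let $\mathcal E$ be the set of reversals of the corresponding excursions, so that $\E\mu_R(\mathcal E)\ge c\bar K$. We first deduce that
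\begin{equation}\label{arch}
\E R(I_6\to I_0)\ge c\bar K .
\end{equation}
Let $R_1=(-6\ell,18\ell)\times(0,168\ell)$. Fix $\gamma\in\mathcal E$. Let $\Gamma$ be its set of inner points, and $\Gamma'$ the mirror image of $\Gamma$ in the line $\{x_1=6\ell\}$. Then $\Gamma\cup\Gamma'$ separates $I_6$ from the upper and lateral sides of $R_1$. Let $Z_\gamma$ be the mass of the excursions of $R_1$ from $I_6$ whose first point in $\Gamma\cup\Gamma'$ exists and belongs to $\Gamma$. Define $Z'_\gamma$ in the same way with $\Gamma'$. Both depend only on weights that $\mu_R(\gamma)$ does not involve, and they have the same law. Their sum is at least the mass from $I_6$ to the upper and lateral sides of $R_1$, whose mean is at least $c\bar K$. So $\P(Z_\gamma\ge\eps\bar K)\ge1/4$ for a small $\eps$, and
\[
\sum_{\gamma\in\mathcal E}\E[\mu_R(\gamma);Z_\gamma\ge\eps\bar K]\ge\tfrac14\E\mu_R(\mathcal E).
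\]
Let $u(y)$ be the probability of leaving $R$ through $I_0$ from $y$. By the Markov property, the excursions from $O$ to $I_0$ that meet $R_1\cap\{u<\eps'\}$ have mean mass at most $C\eps'\bar K$. For small $\eps'$ we can discard them and keep half of the last bound. For each remaining $\gamma$, the event $Z_\gamma\ge\eps\bar K$ implies $R(I_6\to I_0)\ge\eps\eps'\bar K$. Hence
\[
\E[R(O\to I_0);R(I_6\to I_0)\ge\eps\eps'\bar K]\ge c\bar K .
\]
By reversal and \eqref{var}, $\|R(O\to I_0)\|_2\le C\bar K$. Cauchy--Schwarz now gives \eqref{arch}.

Next we lengthen these arches. Let $w=170\ell$ and $R_2=(-7w,10w)\times(0,w)$. For points $a_1<a_2<a_3<a_4$ of its lower side,
\begin{equation}\label{fomin}
R_2(a_1\to a_3)\,R_2(a_2\to a_4)\le R_2(a_1\to a_4)\,R_2(a_2\to a_3).
\end{equation}
Indeed, let $u_j$ be the probability of exiting at $a_j$. If \eqref{fomin} failed, some $u_3-\lambda u_4$ with $\lambda>0$ would be positive at $a_1+e_2$ and negative at $a_2+e_2$. By the maximum principle it would be positive on a path from $a_1+e_2$ to $a_3$, and negative on a path from $a_2+e_2$ to $a_4$. These paths must meet, which is a contradiction.

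Summing \eqref{fomin}, we get for $l\ge j+6$
\[
R_2(I_{j-3}\to I_l)\ge R_2(I_j\to I_l)\,\frac{R_2(I_{j-3}\to I_{j+3})}{R_2(I_j\to I_{j+3})}.
\]
By \eqref{arch} and symmetry the numerator has mean at least $c\bar K$. The denominator has mean at most $C\bar K$. A bounded number of iterations gives $R_2(I_{-1020}\to I_{1200})\ge\eps\bar K$ with probability close to $1$, for small $\eps$. The mass from $I_{-1020}$ that reaches the column $\{x_1=-5w\}$ has mean at most $C\bar K$. So $(-7w,7w)\times(0,w)$ is $t$-open with probability close to $1$. This proves \eqref{RSW}.

\medskip\emph{Step 3.} Suppose that $r>0$. Let $\ell=b^i\to\infty$ along regular indices, and let $n$ be a power of $2$ close to $\sqrt\ell$. Consider the blocks
\[
D_0=[-\ell,\ell)^2,\qquad D_1=[-2b\ell,2b\ell)^2,\qquad D_2=[-4b\ell,4b\ell)^2,
\]
tiled by blocks $B$ of side $n$. Set $F_j=\ell^{-1}\sum_{B\subset D_j}Y_{B,2}$. The vectors $(Y_{B,1},Y_{B,2})/n$ are i.i.d.\ and centered, with bounded fourth moments. So, along a subsequence, all the sums below have jointly Gaussian limits. We first show that $F_1$ is asymptotically independent of $\I_{D_1}$.

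Let $\Psi$ be smooth, compactly supported in $(-4b,4b)^2$, and equal to $x_1$ near $[-2b,2b]^2$. Let $\theta(e)$ be the value of $\Psi(\cdot/\ell)$ at the center of the face on the right of $e$, minus its value on the left. Let $\theta_{B,i}$ be the average of $\theta(y,y+e_i)$ over $y\in B$, and set
\[
T=\sum_e\theta(e)\log W_e-\sum_{B,i}\theta_{B,i}\,\E[X_{B,i}\mid\I_B].
\]
The first sum is a linear combination of logarithms of products around faces. So $T$ is $\I_{D_2}$-measurable. On the edges of $D_1$, $\theta$ is the constant vertical flow $1/\ell$. Hence $T=F_1+T'$ and $F_2=F_1+F'$, where $(T',F')$ is independent of the weights of $D_1$. Moreover $T=\sum\theta_{B,i}Y_{B,i}+O(n/\ell)$ in $L^2$, and $\sum_B\theta_{B,i}=0$. So $\Cov(T,F_2)\to0$, that is, $\Cov(T',F')\to-\tau$, where $\tau=\lim\Var F_1=16b^2r$.

Let $Z\in[0,1]$ be $\I_{D_1}$-measurable. By \eqref{subadd}, $\E[F_2Ze^{i\lambda T}]\to0$. This reads
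\[
\E[F_1Ze^{i\lambda F_1}]\,\E[e^{i\lambda T'}]+\E[Ze^{i\lambda F_1}]\,\E[F'e^{i\lambda T'}]\to0 .
\]
So any subsequential limit $\psi(\lambda)$ of $\E[Ze^{i\lambda F_1}]$ satisfies $\psi'=-\tau\lambda\psi$. Therefore, for every real $a$,
\begin{equation}\label{indep}
\E[Z;F_1>a]-\E[Z]\,\P(F_1>a)\to0 .
\end{equation}

This contradicts the Harnack inequality, as we now show. Let $\mathcal G$ be the event that $\A_\ell$ is $t$-good and $|F_0|\le1/t$. By \eqref{RSW} we can fix $t$ so that $\P(\mathcal G)\ge1/2$. Let $W'$ be a copy of $W$, conditionally independent given $\I_{D_1}$. The two have the same products along closed paths, so $W'_e=W_e\,h(\oe)/h(\ue)$ on the edges of $D_1$ for some $h>0$. They have the same $\beta$, so $h$ is harmonic on $Q_{b\ell}$. The difference $F_0(W')-F_0(W)$ is $2/\ell$ times a sum of $2\ell$ increments of $\log h$ across $D_0$. If $W\in\mathcal G$, it is at most $4\log(1/t)$ in absolute value. Hence $Z=\P(\mathcal G\mid\I_{D_1})$ vanishes almost surely on $\{|F_0|>t'\}$, where $t'=1/t+4\log(1/t)$. By \eqref{indep}, the Gaussian limit $(N_0,N_1)$ of $(F_0,F_1)$ satisfies
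\[
\P(|N_0|\le t'\mid N_1>a)\ge1/2\quad\text{for all }a .
\]
This fails for large $a$, since $\Cov(N_0,N_1)=4r>0$. So $r=0$, and \eqref{CR} proves (i).

\medskip\emph{Step 4.} Given $\rho\le\ell$, we define the \emph{skeleton} $(Y_j)$ of the walk as follows. From $Y_j=y$, the walk runs until it leaves $Q_\ell(x)$, where $x\in\rho\Z^2$ is nearest to $y$. The exit point is $Y_{j+1}$. Let $\Delta=Y_1-Y_0$, seen as a complex number. We call the skeleton \emph{$\eta$-balanced} on a set if, for all $y$ in that set,
\[
|E^\omega_y\Delta|\le\eta\ell,\qquad|E^\omega_y\Delta^2|\le\eta\ell^2,\qquad\big|E^\omega_y[\Delta\bar\Delta]-v\big|\le\eta\ell^2,
\]
where $v\in[\ell^2,2\ell^2]$ does not depend on $y$. The functional central limit theorem for martingales with bounded increments gives the following fact.

\smallskip
(M) \emph{Suppose that $N/\ell\to\infty$, $\eta N/\ell\to0$, and that the skeleton is $\eta$-balanced on $Q_{RN}$ with $R\to\infty$. If $Y_0/N\to y$, then $Y_{\lfloor2tN^2/v\rfloor}/N$ converges in law to Brownian motion started at $y$.}
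\smallskip

Brownian motion started in the middle of an annulus surrounds the hole before leaving the annulus with positive probability. So (M) provides universal constants $i_0$ and $t_0>0$ with the following property. If the skeleton is $b^{-2i_0}$-balanced on $Q_{b^{2i_0}\ell}$, then $\A_{b^{i_0}\ell}$ is $t_0$-good.

Fix $\delta$ with $2\delta^{1/4}\le b^{-3}$, and $t\le t_0$ as in \eqref{RSW}. Call $i$ \emph{nice} if $\P(\A_{b^i}\text{ is $t$-good})\ge1-\delta$. Suppose that at least $3m/4$ indices in $[j,j+m)$ are nice. Take $\rho=b^j$, $\ell=b^{j+m}$ and $x\in\rho\Z^2$. The $m$ annuli around $x$ are independent. So at least $m/2$ of them are $t$-good, except with probability $2^m\delta^{m/4}\le b^{-3m}$. In that case, by \eqref{hit}, the oscillation of a harmonic function decreases by a factor $(1-t)^{m/2}$ from $\bQ_\ell(x)$ to $J=\bQ_\rho(x)$.

Let $\zeta=(x_n-x)/\ell$, where $x_n$ is the last point of an excursion of $Q_\ell(x)$. Let $F$ be one of $\zeta$, $\zeta^2$, $\zeta\bar\zeta$. The ratio $\mu_{Q_\ell(x)}(F;\text{visit }J)/\mu_{Q_\ell(x)}(\text{visit }J)$ is an average over $J$ of the harmonic extension of $F$. By \eqref{basic} and (i), the mean of the denominator tends to infinity with $j$. By \eqref{var}, the ratio is then close in probability to the ratio of the means. For $\zeta$ and $\zeta^2$ the latter vanishes, by invariance under rotation by $\pi/2$. Put $\eta_m=C(1-t)^{m/2}+Cb^{-m}$. A union bound over $x$ gives, for fixed $i$ and $m$, as $j\to\infty$,
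\begin{equation}\label{balanced}
\P(\text{the skeleton is $\eta_m$-balanced on }Q_{b^{2i}\ell})\ge1-Cb^{4i-m}-o(1).
\end{equation}

Take $i=i_0$ and fix a large $m\ge i_0$. For large $j$, \eqref{balanced} shows that $j+m+i_0$ is nice whenever $[j,j+m)$ contains at most $m/4$ indices that are not nice. Regular indices are nice. So there are arbitrarily remote intervals of length $m+i_0$ with at most $m/4$ indices that are not nice. By induction, all indices beyond such an interval are nice. Thus \eqref{balanced} holds for all $i$ and $m$. Given $N$, choose $b^i\le N/\ell<b^{i+1}$, with $m=m(i)$ large and $i\to\infty$ slowly. Then (M) gives (ii). \qed

\section{Proof of Theorem \ref{T1}}

We keep the conventions of Section~4. Thus $L$ is a power of $2$, and we now know that $K=K(L)\sim\log L/(2\pi)$. Fix $1<p<p'<\min(2,\kappa)$. Define
\[
a_L(y)=\frac{G_{Q_L(y)}(y+\frac L2e_1,y)}{g_{Q_L(y)}(y+\frac L2e_1,y)} .
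\]
This is a stationary field with range of dependence $2L$. We show that it measures the time spent at $y$ and that its mean converges.

\medskip\emph{Step 1.} Fix $C_0$. W.o.p., for all points $x,y$, all dyadic scales $\rho\le L$, and all squares or horizontal strips $D\supset Q_L(y)$ of height at most $C_0L$,
\begin{equation}\label{green}
G_D(x,y)-G_{Q_\rho(y)}(x,y)=a_\rho(y)\big(g_D(x,y)-g_{Q_\rho(y)}(x,y)+O(K^{-c})\big).
\end{equation}
Green functions are extended by $0$ outside their domain, and the difference on the right is extended by continuity at $x=y$.

Let first $\rho=L$. Let $\delta=K^{-c_1/2}$ and let $\mathbb D$ be the disc of radius $\delta L$ around $y$. Put $u=G_D(\cdot,y)$ and let $m$ be its maximum outside $\mathbb D$. By Lemma~\ref{quant}(i), near $\partial\mathbb D$ the function $u$ is comparable to $m$ and H\"older continuous at scale $\delta L$. Near $\partial D$ it is small. By Lemma~\ref{quant}(iii), $u=w+O(mK^{-c})$ outside $\mathbb D$, where $w$ solves the planar Dirichlet problem in $D\setminus\mathbb D$ with the boundary values of $u$. Choose $a$ so that $w$ and $ag_D(\cdot,y)$ have the same average on $\partial\mathbb D$. Then $m\le Ca\log K$, and $w-ag_D(\cdot,y)=O(m\delta)$ outside $Q_{L/4}(y)$. So $u=a(g_D(\cdot,y)+O(K^{-c}))$ there.

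The function $u-G_{Q_L(y)}(\cdot,y)$ is harmonic on all of $Q_L(y)$. A second use of Lemma~\ref{quant}(iii) gives \eqref{green} with $a$ in place of $a_L(y)$. Taking $x=y+\frac L2e_1$ shows that $a=a_L(y)(1+O(K^{-c}))$. This settles the case $\rho=L$. The choice $D=Q_{2L}(y)$ then gives $a_{2L}(y)=a_L(y)(1+O(K^{-c}))$. We obtain the general case by adding the estimates at the $O(\log K)$ dyadic scales between $\rho$ and $L$.

\medskip\emph{Step 2.} Let $D_L=\{|x_2|<L\}$, $G_L=G_{D_L}(0,0)$ and $z_L=z_{D_L}(0)$. We show that
\begin{equation}\label{moments}
\|G_L\|_p+\|z_L\|_p+\|a_L(0)\|_p\le K^C .
\end{equation}

We begin with a crude bound. Let $h(x)$ be the probability of leaving $D_L$ before hitting $0$, with $h=1$ outside $D_L$. For a fixed $\ell_0$ we have $G_L\le G_{Q_{\ell_0}}(0,0)/\min_{\partial Q_{\ell_0}}h$. Cover $\partial Q_{\ell_0}$ and the segment from $\ell_0e_2$ to $Le_2$ by a connected family of $O(\log L)$ overlapping squares $\bQ_{|x|/(2b)}(x)$. We can do this so that each of the associated annuli meets a bounded number of the others. If these annuli are $t_i$-good, the Harnack inequality gives $\min_{\partial Q_{\ell_0}}h\ge\prod t_i$. By Lemma~\ref{conseq}(c), if $\ell_0$ is large, the best constants $1/t_i$ have bounded moments of any prescribed order. We split them into a bounded number of independent families. H\"older's inequality and \eqref{tournier} then give $\|G_L\|_{p'}\le L^C$. In particular Lemma~\ref{ident}(iii) applies to $D_L$.

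Next let $u=G_{D_{2L}}(\cdot,0)$. The difference $G_{2L}-G_L$ is an average of $u$ over $\partial D_L$. Every $x\in\partial D_L$ is joined to $0$ by a path on which $u\ge u(x)$. If $\A_{L/b}$ is $t$-good, \eqref{hit} gives $u\ge t(G_{2L}-G_L)$ on $\bQ_{L/b}$. Therefore
\[
z_{2L}\ge t\,(G_{2L}-G_L)\,\mu_{D_{2L}}(\text{visit }\bQ_{L/b}).
\]
By \eqref{basic}, \eqref{tails} and Lemma~\ref{conseq}(c), the annulus is $t$-good and the last mass exceeds $tK$, except with probability $2(Ct)^{cK}$. Since $K\ge c\log L$, this is an arbitrarily large negative power of $L$ when $t$ is small. On the exceptional event we use the crude bound. With Lemma~\ref{ident}(iii) we get
\[
\|G_{2L}\|_p\le\|G_L\|_p+\frac C{\log L}\|G_{2L}\|_p+\frac1L .
\]
Hence $\|G_L\|_p\le(\log L)^C$. This implies \eqref{moments}, because $a_L(0)\le CG_L$.

\medskip\emph{Step 3.} We show that $\E a_L(0)$ converges to a limit $a_\infty\in(0,\infty)$. Subtracting \eqref{green} for $D_L$ from \eqref{green} for $D_{2L}$, at $x=y=0$, we get w.o.p.
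\begin{equation}\label{dG}
G_{2L}-G_L=a_L(0)\Big(\frac{\log2}{2\pi}+O(K^{-c})\Big).
\end{equation}

To evaluate $z_L$, we stop the excursions on the lines $\{x_2=\pm L/2\}$. On each line we get a measure distributed as $\nu_{L/2}$, integrated against $G_{D_L}(\cdot,0)$. This measure has mean density $k(L/2)=(2K/L)(1+O(K^{-c}))$ and is concentrated by \eqref{var}. By Lemma~\ref{conseq}(b), only the points with $|x_1|\le K^\eps L$ matter. There we use \eqref{green} with $\rho=L/2$. The integral of $g_{D_L}(\cdot,0)$ over each line is $L/4$. Hence, w.o.p.,
\begin{equation}\label{z}
z_L=a_L(0)\,K\,(1+O(K^{-c})).
\end{equation}

By \eqref{moments} we may take expectations in \eqref{dG} and \eqref{z}, with additive errors smaller than any power of $1/K$. By Lemma~\ref{ident}(iii), $\E z_L\ge4\alpha$ and $\E z_{2L}-\E z_L=\E[G_{2L}-G_L]$. Together with Proposition~\ref{increment}, this gives
\[
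\frac{\E z_{2L}}{\E z_L}=1+\frac{\log2}{2\pi K}+O(K^{-1-c})=\frac{K(2L)}{K(L)}+O(K^{-1-c}).
\]
For $L=2^j$ the error is $O(j^{-1-c})$, which is summable. So $\E z_L/K(L)$ has a positive finite limit $a_\infty$. By \eqref{z}, $\E a_L(0)\to a_\infty$.

\medskip\emph{Step 4.} Let $\ell$, $r$ and $\rho$ be powers of $2$ close to $LK^{-1/8}$, $\ell K^{-A_1}$ and $rK^{-A_2}$. Here $A_1$ is large and $A_2$ is much larger. We consider the skeleton with parameters $\rho$ and $\ell$. By Lemma~\ref{quant}(i), (ii) and symmetry, it is w.o.p.\ $K^{-1/3}$-balanced on $Q_{KL}$. By Proposition~\ref{soft}, $v=(4+o(1))\int g_{Q_\ell}(0,y)\,dy$.

It remains to estimate the duration of the steps. The inequality of von Bahr and Esseen \cite{vBE} states that $\E|\sum U_i|^p\le2\sum\E|U_i|^p$ for independent centered variables and $1\le p\le2$. With \eqref{moments}, it shows that the average of $a_\rho$ over a square of side $r$ is within $K^C(\rho/r)^{2-2/p}$ of its mean in $L^p$. The same holds for the field $G_{Q_\rho(y)}(y,y)$. Tile $Q_{2KL}$ by squares of side $r$. If $A_2$ is large, then with probability $1-O(K^{-2})$, on all these squares, the average of the first field is $a_\infty+o(1)$ and that of the second is at most $K^C$.

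Let $Q$ be one of the squares used by the skeleton in $Q_{KL}$. The mean exit time of $Q$ from $x$ is $\sum_yG_Q(x,y)$. If $y$ is at distance at least $\eps\ell$ from $\partial Q$, we apply \eqref{green}, with a power of $2$ close to $\eps\ell$ in place of $L$. For the other $y$, we bound $G_Q$ by the Green function of the concentric square of double size and apply \eqref{green} again. The terms $G_{Q_\rho(y)}(x,y)$ add up to at most $Cr^2K^C=o(\ell^2)$. We use the averages of $a_\rho$ and then let $\eps\to0$. We find that the mean exit time is at most $C\ell^2$ from every point of $Q$. From the points within $\rho$ of the center, it equals
\[
(a_\infty+o(1))\int g_{Q_\ell}(0,y)\,dy=(1+o(1))\,\frac{a_\infty v}4 .
\]
By the Markov property, the second moment of the exit time is at most $C\ell^4$.

For each fixed $\eps$, the events used in this step fail with probability $O(j^{-2})$ when $L=2^j$. By the Borel--Cantelli lemma, almost surely they hold for all large $j$. Fix such an environment, and let $N\to\infty$ with $L\le N<2L$. By (M), $Y_{\lfloor2tN^2/v\rfloor}/N$ converges to Brownian motion. By Doob's inequality, the first $2tN^2/v$ steps of the skeleton take time $a_\infty tN^2/2+o(N^2)$ in probability, uniformly for bounded $t$. During one step the walk moves by $O(\ell)=o(N)$. Taking $N=\sqrt n$, we obtain Theorem~\ref{T1} with $\sigma^2=2/a_\infty$. \qed

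\end{document}
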